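\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Pokrovsky--Talapov law for subcritical planar random-cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the cost of forcing a small positive density $\rho$ of distinct clusters to cross a large rectangle in the random-cluster model on $\Z^2$, for every $q\ge1$ and every $p<p_c(q)$. Per unit area it is $\tau\rho+\pi^2\rho^3/(6\kappa)+o(\rho^3)$, where $\tau$ is the inverse correlation length and $\kappa$ is the stiffness of one long cluster. This is the law predicted for a dilute gas of domain walls by the free fermion approximation.

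It follows that a fugacity for crossing clusters produces a transition with exponent $3/2$. We also show that, in the dilute limit, the positions of the clusters along a typical vertical line form the sine process.
\end{abstract}

\tableofcontents

\section{Introduction}

Lines which wander in the plane but cannot meet push one another apart. Gruber and Mullins \cite{GM} noticed in 1967, for the steps on a crystal surface, that this costs a free energy proportional to the cube of the density of lines. Pokrovsky and Talapov \cite{PT} found the same law for the domain walls in an adsorbed monolayer, by treating the walls as trajectories of free fermions. The law is predicted to hold universally for dilute walls with short-range repulsion \cite{Fisher}, with a coefficient depending only on the stiffness of a single wall \cite{AAY}. We prove it here for the long clusters of the subcritical random-cluster model, using no exact solution and no small parameter other than the density.
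\medskip

Fix $q\ge1$ and $0<p<p_c(q)=\sqrt q/(1+\sqrt q)$, and let $\phi$ be the random-cluster measure on $\Z^2$. The case $q=1$ is Bernoulli percolation. For integer $q\ge2$, long clusters represent by duality the interfaces of the low-temperature Potts model. Let $\tau(\alpha)$ be the rate of exponential decay of connection probabilities in the direction making angle $\alpha$ with the horizontal. The \emph{tension} and the \emph{stiffness} are the positive numbers
$$\tau=\tau(0),\qquad \kappa=\tau(0)+\tau''(0).$$

Let $R=\{0,\dots,L\}\times\{1,\dots,W\}$, and let $\phi_R$ be the random-cluster measure on $R$ with any boundary condition. A \emph{crossing cluster} is a component of the configuration in $R$ which meets both the left and the right side. Let $N$ be the number of crossing clusters.

We always let $L,W\to\infty$ first, with no restriction on their ratio. Thus $o(\rho^3)$ denotes a quantity $a(L,W,\rho)$ with $\lim_{\rho\to0}\limsup_{L,W\to\infty}|a|/\rho^3=0$.

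\begin{theorem}\label{cubic}
For every $q\ge1$ and $0<p<p_c(q)$, as $\rho\to0$,
$$-\frac1{LW}\log\phi_R(N\ge\rho W)=\tau\rho+\frac{\pi^2}{6\kappa}\rho^3+o(\rho^3).$$
\end{theorem}

Laws of this kind are well understood in exactly solved models, such as dimers and the zero-temperature Ising crystal \cite{CK,FS,KOS}. Giuliani, Mastropietro, Renzi and Toninelli \cite{GMRT} recently proved the Pokrovsky--Talapov law for weak non-integrable perturbations of the dimer model. For the random-cluster model, the closest result we know is that of D'Alimonte \cite{DA}: a \emph{fixed} number of long clusters, conditioned to be disjoint, converge to nonintersecting Brownian bridges. See also \cite{IOVW} for one interface along a wall and \cite{DGO} for a pair of interfaces at the first-order Potts transition. In Theorem \ref{cubic} the number of clusters is proportional to the size of the system, and their spacing stays bounded while their length goes to infinity.

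The law is often stated in Legendre dual form, with a reward $\mu$ per unit length for each wall.

\begin{theorem}\label{threehalves}
For $0\le\mu\le\tau$, the quantity $\frac1{LW}\log\phi_R[e^{\mu LN}]$ tends to $0$. As $\mu\downarrow\tau$,
$$\frac1{LW}\log\phi_R[e^{\mu LN}]=(1+o(1))\,\frac{2\sqrt{2\kappa}}{3\pi}\,(\mu-\tau)^{3/2}.$$
Under the measure proportional to $e^{\mu LN}\phi_R$, the ratio of $N/W$ to $\frac1\pi\sqrt{2\kappa(\mu-\tau)}$ tends to $1$ in probability.
\end{theorem}

The free fermion picture also predicts the spacings between walls \cite{JEB}. For a crossing cluster $\Gamma$, let $h_\Gamma(x)$ be the height of its lowest vertex in column $x$. Condition $\phi_R$ on $N\ge\rho W$, choose independently a uniform column $x\in\{0,\dots,L-1\}$ and a uniform height $y\in[0,W]$, and set
$$\Xi=\{\rho\,(h_\Gamma(x)-y)~:~\Gamma\text{ a crossing cluster}\}.$$
Let $\Xi_{\sin}$ be the \emph{sine process}, the determinantal process on $\R$ with kernel $\frac{\sin\pi(u-v)}{\pi(u-v)}$.

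\begin{theorem}\label{sine}
As $\rho\to0$, $\Xi$ converges in law to $\Xi_{\sin}$: for every compactly supported $C^1$ function $f\ge0$,
$$\E\, e^{-\sum_{\xi\in\Xi}f(\xi)}=\E\, e^{-\sum_{\xi\in\Xi_{\sin}}f(\xi)}+o(1).$$
\end{theorem}

The proofs have three parts. Monotonicity bounds the system of clusters above and below by systems of independent clusters with a constraint, and Ornstein--Zernike theory \cite{CIV,OV} turns each of these into a random walk. We then cut the walks into groups of fixed size and time intervals of fixed diffusive length. On these cells the ordinary invariance principle applies, and a Lagrange multiplier for the width of a group lets us multiply the estimates together. This step is a relative of the box localization used for dilute Bose gases \cite{LY,ARS}. Finally, ordered Brownian motions are free fermions \cite{KM,Gir}. Their ground state energy gives Theorem \ref{cubic}, and the stability of their ground state gives Theorem \ref{sine}.

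\section{Background}

\subsection{Random-cluster measures}

On a finite graph $G$, the free measure $\phi^0_G$ gives a configuration a probability proportional to $p^{\#\text{open}}(1-p)^{\#\text{closed}}q^{\#\text{clusters}}$. We use the following facts, for which see \cite{Grimmett}. These measures and $\phi$ satisfy the FKG inequality. For $G\subset\Z^2$, the measure $\phi^0_G$ is stochastically dominated by the restriction of $\phi$. Given that all edges leaving a finite vertex set are closed, the configuration inside it is independent of the rest and has the free law.

Changing the boundary condition on $R$, or replacing $\phi_R$ by the restriction of $\phi$, changes probabilities by a factor $e^{O(L+W)}$. Such factors will always be negligible. We write $\Cl(u)$ for the cluster of $u$.

For $p<p_c(q)$ connection probabilities decay exponentially \cite{BDC}. The rate extends to a norm $\tau(x)$ on $\R^2$, and $\phi(0\leftrightarrow x)\le e^{-\tau(x)}$. This norm is the support function of a convex body $\mathcal K$ whose boundary is analytic with positive curvature \cite{CIV}. The rightmost point of $\mathcal K$ is $(\tau,0)$, and the radius of curvature there is $\kappa$. Since $\partial\mathcal K$ is smooth, for each $\delta>0$ there is a $c>0$ with
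\begin{equation}\label{offaxis}
e^{\tau x_1}\phi(0\leftrightarrow x)\le e^{-c|x|}\qquad\text{whenever }|x_2|>\delta x_1.
\end{equation}

\subsection{Long clusters}

Let $\mathcal Y=\{x:|x_2|\le x_1\}$. Consider finite connected subgraphs $\gamma$ of $\Z^2$ containing $0$ and a marked vertex $X(\gamma)=(\theta,\zeta)$, the \emph{displacement}. Call $\gamma$ an \emph{initial piece} if $\gamma\subset X(\gamma)-\mathcal Y$, a \emph{final piece} if $\gamma\subset\mathcal Y$, and a \emph{piece} if both hold. We concatenate such graphs by placing the origin of each at the marked vertex of the previous one. The points of gluing are the \emph{junctions}.

The following theorem is due to Campanino, Ioffe and Velenik \cite{CIV} and Ott and Velenik \cite{OV}. It is stated in this form in \cite[Theorem 2.1]{IOVW}.

\begin{theorem}[\cite{CIV,OV}]\label{OZ}
There are finite positive measures $w_-,w_+$ on initial and final pieces, a probability measure $w$ on pieces, and constants $A,c,\delta_0>0$ with the following properties. Under each of the three measures $|X|$ has exponential tails. Let $\nu_x$ be the image under concatenation of $\sum_{j\ge0}w_-\otimes w^{\otimes j}\otimes w_+$, restricted to sequences of total displacement $x$, and let
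$$\M_x(\Gamma)=e^{\tau x_1}\phi(\Cl(0)=\Gamma)\one_{x\in\Gamma}.$$
If $|x_2|\le\delta_0x_1$, then $\M_x$ and $\nu_x$ differ by at most $Ae^{-c|x|}$ in total variation.
\end{theorem}

We may assume $\theta\ge1$ under $w$, since any mass on the one-vertex piece can be summed out. Then at most one value of $j$ gives a prescribed horizontal displacement. Hence the measures $\nu_x$, summed over a column, have total mass at most $|w_-||w_+|$.

\begin{lemma}\label{moments}
Under $w$ we have $\E\zeta=0$ and $\E\zeta^2/\E\theta=1/\kappa$.
\end{lemma}

\begin{proof}
This is standard. If $\E\zeta\ne0$, the mass of $\nu_x$ would decay exponentially along the horizontal axis, contradicting the definition of $\tau$. So $\E\zeta=0$, and the mass of $\nu_x$ decays exponentially outside the cone $|x_2|\le\delta_0x_1$. By (\ref{offaxis}) and Theorem \ref{OZ}, for small $a,b$ the series $\sum_xe^{(\tau-a)x_1+bx_2}\phi(0\leftrightarrow x)$ converges exactly when $\E e^{-a\theta+b\zeta}<1$. Near $(\tau,0)$ the boundary of $\mathcal K$ is therefore the curve $\E e^{-a\theta+b\zeta}=1$, that is, $a=b^2\E\zeta^2/(2\E\theta)+O(b^3)$. It is also given by $a=b^2/(2\kappa)+O(b^3)$.
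\end{proof}

A \emph{chain} is an infinite concatenation of independent pieces with law $w$. It starts at a lattice point, which may be random but is independent of the pieces.

\begin{lemma}\label{decomp}
For $\eps\in(0,\frac12)$ there are $A\ge1$ and $c>0$ such that, for large $L$,
$$e^{\tau L}\phi(\Cl(0)\in\cdot\,,~\Cl(0)\text{ meets column }L)\le\M'+\M''.$$
Here $\M''$ has mass at most $Ae^{-cL}$, and $\M'$ is at most $A$ times the law of a random graph with the following property. In the columns $\lfloor\eps L\rfloor,\dots,\lfloor(1-\eps)L\rfloor$, it has the same vertices as a chain started in a column of $[0,\eps L)$.
\end{lemma}

\begin{proof}
The left side is at most $\sum_{x_1=L}\M_x$. Put into $\M''$ the terms with $|x_2|>\delta_0L$, the errors $|\M_x-\nu_x|$, and the part of the $\nu_x$ in which the initial or the final piece has $\theta\ge\eps L$. What remains is the image of a restriction of $w_-\otimes w^{\otimes\infty}\otimes w_+$. Its initial and final pieces add no vertices to the chain in the stated columns.
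\end{proof}

\subsection{Scaling}\label{scaling}

We measure time and height by $s=\rho^2x_1/\kappa$ and $z=\rho x_2$, and put
$$T=\rho^2L/\kappa,\qquad k=\lceil\rho W\rceil.$$
Thus $kT\sim\rho^3LW/\kappa$. A statement holds \emph{in the dilute limit} if, for every sufficiently small $\rho$, it holds once $L$ and $W$ are large enough.

For a chain let $S(s)$ be the rescaled polygonal path through its junctions. The piece \emph{over} $s$ is the one whose horizontal range, taken closed on the left and open on the right, contains $\kappa s/\rho^2$. A piece is \emph{short} if $\theta\le\rho^{-1/2}$ and \emph{long} otherwise. Given independent chains, let $\F_s$ be generated by their starting points and their pieces up to and including those over $s$. We need two properties.

\begin{enumerate}
\item[(C1)] If the piece over $s$ is short, every vertex of the chain in column $\lfloor\kappa s/\rho^2\rfloor$ has rescaled height within $\sqrt\rho$ of $S(s)$.
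\item[(C2)] Fix $t$ and condition on $\F_s$, with the piece over $s$ short. As $\rho\to0$, uniformly in $s$ and in the conditioning, $S(s+\cdot)-S(s)$ converges in law on $[0,t]$ to standard Brownian motion. The probability of a long piece over $[s,s+t]$ tends to $0$.
\end{enumerate}

The first holds because a piece lies in a diamond of vertical extent $\theta$. The second follows from Donsker's theorem, the law of large numbers for $\theta$, Lemma \ref{moments} and the exponential tails.

\subsection{Determinantal processes}

Let $K$ be the kernel of an orthogonal projection on $L^2(\R)$. The associated determinantal process satisfies
\begin{equation}\label{fredholm}
\E e^{-\sum f(\xi)}=\det(1-\sqrt\chi K\sqrt\chi),\qquad\chi=1-e^{-f};
\end{equation}
see \cite{Sosh}. If $K$ has rank $n$, and $F$ changes by at most $1$ when a point is added or removed, then by Pemantle and Peres \cite[Theorem 3.5]{PP}
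\begin{equation}\label{concentration}
\P(|F-\E F|\ge a)\le5\exp\Big(-\frac{a^2}{16(a+2n)}\Big).
\end{equation}

From now on fix a $C^1$ function $f\ge0$ supported in $[-r,r]$. Put $m=1-\E e^{-\sum_{\xi\in\Xi_{\sin}}f(\xi)}$. For a finite collection $z=(z_1,\dots,z_n)$ of real numbers define
$$F(z)=\int_\R\big(1-e^{-\sum_if(z_i-y)}\big)\,dy-mn.$$
This function is symmetric and translation invariant. With $M=1+\|f\|_1+\|f'\|_1+2r$ it has the following properties.

\begin{enumerate}
\item[(F1)] Adding or removing a point changes $F$ by at most $M$. In particular $|F(z)|\le Mn$.
\item[(F2)] Moving a point a distance $a$ changes $F$ by at most $Ma$.
\item[(F3)] If $\max z\le\min z'$, then $|F(z\cup z')-F(z)-F(z')|\le M$.
\end{enumerate}

For (F3), note that the only $y$ which contribute to the difference are within distance $r$ of both collections, and these lie in an interval of length $2r$.

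\section{Comparison with independent clusters}

The next two lemmas are standard consequences of monotonicity. Comparisons with a product system are also the basis of \cite{DA}. Neither lemma loses any factor, which matters when the number of clusters is large.

\begin{lemma}\label{above}
Let $u_1,\dots,u_k\in R$. One can couple a configuration $\omega$ of law $\phi_R^0$ with independent configurations $\omega_1,\dots,\omega_k$ of law $\phi$ so that, whenever the $u_i$ lie in distinct clusters of $\omega$, we have $\Cl_\omega(u_i)\subset\Cl_{\omega_i}(u_i)$ for all $i$.
\end{lemma}

\begin{proof}
Reveal the clusters one at a time. Let $R_i$ be the graph induced on the vertices of $R$ not in the first $i-1$ clusters. Given those clusters, the configuration on $R_i$ has law $\phi^0_{R_i}$, which is dominated by $\phi$. Sample $\omega_i'$ of law $\phi^0_{R_i}$ and $\omega_i$ of law $\phi$ with $\omega_i'\le\omega_i$ on $R_i$. Keep from $\omega_i'$ only the cluster of $u_i$, or nothing if $u_i\notin R_i$. At the end fill in the rest of $\omega$ with its conditional law. The law of $\omega_i$ given everything sampled earlier is always $\phi$, so the $\omega_i$ are independent.
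\end{proof}

\begin{lemma}\label{below}
If $\Gamma_1,\dots,\Gamma_k$ are vertex-disjoint finite connected subgraphs of $\Z^2$, then
$$\phi(\text{every }\Gamma_i\text{ is a cluster})\ge\prod_i\phi(\Gamma_i\text{ is a cluster}).$$
\end{lemma}

\begin{proof}
Let $G_i$ be the graph induced on the vertices of $\Gamma_i$, and let $D_i$ be the event that all edges leaving $G_i$ are closed. The left side is $\phi(\bigcap D_i)\prod\phi^0_{G_i}(\Gamma_i)$ and the right side is $\prod\phi(D_i)\phi^0_{G_i}(\Gamma_i)$. The events $D_i$ are decreasing, so FKG applies.
\end{proof}

\section{Ordered Brownian motions}

\subsection{The ground state}

Let $H=-\frac12\Delta$ with Dirichlet boundary conditions on the chamber
$$\mathbb W=\{0<z_1<\dots<z_n<\Lambda\}.$$
Put $e_j(u)=\sqrt{2/\Lambda}\sin(\pi ju/\Lambda)$. The functions $\Phi_I(z)=\det(e_{i_a}(z_b))_{a,b}$, for sets $I=\{i_1<\dots<i_n\}$ of positive integers, form an orthonormal basis of eigenfunctions. Their eigenvalues are $E_I=\frac{\pi^2}{2\Lambda^2}\sum_ai_a^2$. The smallest, attained at $I_0=\{1,\dots,n\}$, is
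\begin{equation}\label{E0}
E_0=\frac{\pi^2n(n+1)(2n+1)}{12\Lambda^2}\ge\frac{\pi^2n^3}{6\Lambda^2}.
\end{equation}
The density $\Phi_I^2$ is that of the determinantal process with kernel $K_I=\sum_{j\in I}e_j\otimes e_j$.

We first show that every state of nearly minimal energy has nearly the local statistics of the sine process.

\begin{lemma}\label{rigid}
For every $\eta>0$ there is a $\delta\in(0,1)$ such that the following holds for all large $n$. If $|\Lambda/n-1|\le\delta$, $\|\psi\|_2=1$ and $\langle\psi,H\psi\rangle\le E_0+\delta^3n$, then $|\langle\psi,F\psi\rangle|\le\eta n$.
\end{lemma}

\begin{proof}
Encode $I$ by the partition with parts $b_a=i_a-a$, which are nonnegative and nondecreasing in $a$. Let $|b|=\sum b_a$. By Chebyshev's sum inequality and $\Lambda\le2n$,
$$E_I-E_0\ge\frac{\pi^2}{\Lambda^2}\sum_aab_a\ge\frac{\pi^2n|b|}{2\Lambda^2}\ge\frac{|b|}n.$$
Let $\mathcal I$ be the family of sets $I$ with $|b|\le\delta^2n^2$. Write $\psi=\psi'+\psi''$, where $\psi'$ is the projection onto the span of the $\Phi_I$ with $I\in\mathcal I$. The energy bound gives $\|\psi''\|_2^2\le\delta$.

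An integer $j$ has at most $e^{\pi\sqrt{2j/3}}$ partitions, so $|\mathcal I|\le e^{3\delta n}$ for large $n$. Moreover, if $I$ has $j$ elements larger than $n$, then the last $j$ parts $b_a$ are at least $j$. Hence $j\le\delta n$ for $I\in\mathcal I$.

Next we estimate the mean $\E_IF$ under $\Phi_I^2$. We have
$$K_{I_0}(u,v)=\frac{D(u-v)-D(u+v)}{2\Lambda},\qquad D(u)=\frac{\sin((n+\frac12)\pi u/\Lambda)}{\sin(\pi u/2\Lambda)}.$$
Suppose $n\to\infty$ and $\Lambda/n\to1$. Then this kernel converges to the sine kernel, uniformly on windows of bounded length whose distance to the ends of $[0,\Lambda]$ tends to infinity. So $\E_{I_0}F/n\to0$ by (\ref{fredholm}).

For finite rank operators $0\le P,P'\le1$ we have $|\det(1-P)-\det(1-P')|\le\|P-P'\|_1$. Indeed, along the segment from $P$ to $P'$ the adjugate of $1-P$ has norm at most $1$. Apply this in (\ref{fredholm}) and integrate over the translates of $f$. For $I\in\mathcal I$ we get
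$$|\E_IF-\E_{I_0}F|\le\sum_{j\in I\triangle I_0}\iint\chi(u-y)e_j(u)^2\,du\,dy\le2M\delta n.$$
Thus $|\E_IF|\le\eta n/4$ for all $I\in\mathcal I$, if $\delta$ is small and $n$ is large.

By (F1) and (\ref{concentration}), the set $\mathcal B=\{|F|>\eta n/2\}$ has mass at most $5e^{-cn}$ under each of these $\Phi_I^2$, with $c>0$ depending only on $\eta$ and $M$. Take $\delta\le c/6$. By Cauchy--Schwarz, $|\psi'|^2\le\sum_{I\in\mathcal I}\Phi_I^2$ pointwise, so
$$\int_{\mathcal B}|\psi|^2\le10e^{-cn/2}+2\delta.$$
Hence $|\langle\psi,F\psi\rangle|\le\eta n/2+Mn(10e^{-cn/2}+2\delta)$. This is at most $\eta n$ for small $\delta$ and large $n$.
\end{proof}

The next bound is linear in $\Lambda$. This is what will allow us to add it over groups of unequal widths.

\begin{lemma}\label{energy}
For every $\eta>0$ there is a $\lambda_0\in(0,1/M]$ such that, for all large $n$, all $|\lambda|\le\lambda_0$ and all $\Lambda=\ell n>0$,
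$$H-\lambda F\ge n\Big(\frac{\pi^2}2-\frac{\pi^2\ell}3-\eta|\lambda|\Big).$$
\end{lemma}

\begin{proof}
By (\ref{E0}),
$$\frac{E_0}n\ge\frac{\pi^2}{6\ell^2}=\frac{\pi^2}2-\frac{\pi^2\ell}3+\frac{\pi^2(\ell-1)^2(2\ell+1)}{6\ell^2}.$$
Take $\delta$ from Lemma \ref{rigid}. For $|\ell-1|>\delta$ the last term is at least some $c(\delta)>0$. Choose $\lambda_0$ with $\lambda_0M\le\min(c(\delta),\delta^3)$.

Let $\|\psi\|_2=1$. If $|\ell-1|>\delta$, or if $\langle\psi,H\psi\rangle>E_0+\delta^3n$, the surplus energy exceeds $|\lambda|Mn\ge|\lambda\langle\psi,F\psi\rangle|$. In the remaining case Lemma \ref{rigid} applies.
\end{proof}

\subsection{An exponential moment}

Let $B=(B_1,\dots,B_n)$ be independent standard Brownian motions started at $z$. Write $d(z)=\max z-\min z$.

\begin{prop}\label{brownian}
Let $\eta,\lambda_0$ be as in Lemma \ref{energy}, let $|\lambda|\le\lambda_0$ and $\eps\in(0,1)$, and put $t=32/\eps$. For all large $n$ and all $z\in\R^n$,
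\begin{multline*}
\E_z\Big[\one_{\{B_1\le\dots\le B_n\text{ on }[0,t]\}}\exp\Big(\lambda\int_0^tF(B(s))\,ds-\frac{\pi^2}3t\,d(z)\Big)\Big]\\
\le\exp\Big(-nt\Big(\frac{\pi^2}2-\eta|\lambda|-\eps\Big)\Big).
\end{multline*}
\end{prop}

\begin{proof}
Since $|\lambda F|\le n$, the claim is trivial if $d=d(z)\ge3n$. So let $d<3n$. Brownian paths which touch also cross almost surely, so we may assume $z_1<\dots<z_n$ and use strict inequalities in the event.

Put $\alpha=\eps/30$ and $\Lambda=\ell n=d+2\alpha n$, so that $\ell\le4$. Translate $z$ so that $z_1=\alpha n$. The event that some path leaves $(0,\Lambda)$ before time $t$ contributes at most $2n\exp(nt-\alpha^2n^2/2t)$. For large $n$ this is less than half of the claimed bound.

By the Feynman--Kac formula, the remaining contribution is $e^{-\pi^2td/3}v_t(z)$, where $v_t=e^{-t(H-\lambda F)}1$. The free heat kernel at time $1$ has $L^2$ norm at most $1$. Applying the Markov property at time $1$ and Cauchy--Schwarz gives $v_t(z)\le e^n\|v_{t-1}\|_2$. Also $\|1\|_2=(\Lambda^n/n!)^{1/2}\le(4e)^{n/2}\le e^{2n}$. Lemma \ref{energy} and $\pi^2/2<5$ now give
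$$v_t(z)\le\exp\Big(8n-nt\Big(\frac{\pi^2}2-\frac{\pi^2\ell}3-\eta|\lambda|\Big)\Big).$$
Finally $8/t=\eps/4$ and $\pi^2\ell/3\le\pi^2d/(3n)+\eps/4$. So this contribution is at most $e^{-\eps nt/2}$ times the claimed bound.
\end{proof}

\section{The upper bound}

\subsection{Statement}

Disjoint connected subgraphs of $R$ which meet both its left and right sides are ordered from bottom to top. If $\Gamma'$ is above $\Gamma$, then $h_\Gamma(x)<h_{\Gamma'}(x)$ in every column $x$. Indeed, the downward ray from any vertex of $\Gamma'$ must hit a crossing path in $\Gamma$. For an ordered family $\Gamma_1,\dots,\Gamma_k$ of such subgraphs write
$$h_i(s)=\rho\,h_{\Gamma_i}(\lfloor\kappa s/\rho^2\rfloor),\qquad h=(h_1,\dots,h_k).$$
Given graphs $C_1,\dots,C_k\subset\Z^2$, define
$$\Psi(C_1,\dots,C_k)=\max\ \exp\Big(\lambda\int_0^TF(h(s))\,ds\Big).$$
The maximum is over ordered families with $\Gamma_i\subset C_i$, and $\Psi=0$ if there is none. When $|\lambda|\le1/M$ we have $\Psi\le e^{kT}$. Let
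$$Z_\lambda(k)=\max_{u_1,\dots,u_k}\phi^{\otimes k}\big[\Psi(\Cl_{\omega_1}(u_1),\dots,\Cl_{\omega_k}(u_k))\big],$$
where the $u_i$ range over the left side of $R$.

On the event $N\ge k$, let $h$ refer to the lowest $k$ crossing clusters. Sum over the set of their lowest vertices in column $0$ and apply Lemma \ref{above}. This gives
\begin{equation}\label{reduction}
\phi^0_R\Big[\one_{\{N\ge k\}}\exp\Big(\lambda\int_0^TF(h(s))\,ds\Big)\Big]\le2^WZ_\lambda(k).
\end{equation}

\begin{prop}\label{upper}
Let $\eta\in(0,1]$, let $\lambda_0$ be as in Lemma \ref{energy}, and let $|\lambda|\le\lambda_0$ and $\eps>0$. In the dilute limit,
$$Z_\lambda(k)\le\exp\Big(-\tau kL-kT\Big(\frac{\pi^2}6-\eta|\lambda|-\eps\Big)\Big).$$
\end{prop}

We prove this with $46\eps$ in place of $\eps$, for $\eps<1/10$. Fix $t$ and an $n\ge1/\eps$ for which Proposition \ref{brownian} holds. These stay fixed as $\rho\to0$.

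\subsection{Cells}

The function $\Psi$ vanishes unless every cluster meets column $L$. Apply Lemma \ref{decomp} to each of the $k$ clusters and expand the product of the measures $\M'+\M''$. Leaving out the factor $e^{-\tau kL}$, the terms with more than $\eps k$ factors $\M''$ contribute at most
$$(2A)^ke^{-c\eps kL}e^{kT}\le e^{-2kT}$$
in the dilute limit, because $T/L=\rho^2/\kappa$ is small.

Each of the at most $2^k$ other terms involves $k'\ge(1-\eps)k$ independent chains. We will bound $\Psi$ by a function $\Psi^*$ of these chains alone. Such a term is then at most $A^k\E\Psi^*$.

Keeping the chains in the order of their indices, form $G=\lfloor k'/n\rfloor$ groups of $n$ consecutive ones. Let $S^g$ be the vector of rescaled paths in group $g$. Take $J=\lfloor(1-2\eps)T/t\rfloor$ consecutive time intervals $[s_j,s_j+t]$, starting at $s_1=\eps T$. A \emph{cell} is a pair $(g,j)$. For large $L$ and $W$,
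$$(1-5\eps)kT\le ntGJ\le kT.$$
A cell is \emph{good} if all pieces of the chains in group $g$ over $[s_j,s_j+t]$ are short. Let $V$ be $nt$ times the number of good cells.

\begin{lemma}\label{fewbad}
In the dilute limit, $\P(V<(1-6\eps)kT)\le e^{-3kT}$.
\end{lemma}

\begin{proof}
On this event at least $\eps kT/(nt)$ cells are not good. A long piece of horizontal length $\theta$ spoils at most $\rho^2\theta/(\kappa t)+2\le3\sqrt\rho\,\theta$ cells. Only the first $L$ pieces of each chain are relevant, so the long ones among these have total length at least $\eps kT/(3nt\sqrt\rho)$.

Choose $c>0$ with $C=\E e^{2c\theta}<\infty$. Then $\E\exp(c\theta\one_{\text{long}})\le1+Ce^{-c/\sqrt\rho}$. By Markov's inequality, the probability in question is at most
$$\exp\Big(-\frac{c\eps kT}{3nt\sqrt\rho}+CkLe^{-c/\sqrt\rho}\Big).$$
Since $L=\kappa T/\rho^2$, this is at most $e^{-3kT}$ for small $\rho$.
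\end{proof}

If the cell $(g,j)$ is good, and $S^g_i\le S^g_{i+1}+2\sqrt\rho$ on $[s_j,s_j+t]$ for all $i<n$, set
$$Y_{g,j}=\exp\Big(\lambda\int_{s_j}^{s_j+t}F(S^g(s))\,ds-\frac{\pi^2}3t\,d(S^g(s_j))\Big).$$
Otherwise set $Y_{g,j}=0$. Put $a=\pi^2/2-\eta|\lambda|-2\eps$, which lies in $(0,5)$.

\begin{lemma}\label{onecell}
For small $\rho$, $\E[Y_{g,j}\mid\F_{s_j}]\le e^{-ant}$ for every cell and every conditioning.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence $\rho\to0$. The pieces over $s_j$ must then be short. Since $Y_{g,j}\le\exp(nt-\pi^2t\,d(S^g(s_j))/3)$, the widths $d(S^g(s_j))$ must stay bounded. After translating and passing to a subsequence, $S^g(s_j)$ converges to some $z$. By (C2), $S^g(s_j+\cdot)$ converges in law to Brownian motion started at $z$.

For $\alpha>0$, drop the requirement that the cell be good and replace $2\sqrt\rho$ by $\alpha$ in the definition of $Y_{g,j}$. This gives a bounded upper semicontinuous function of the path, which dominates $Y_{g,j}$ for small $\rho$. Let $\rho\to0$ and then $\alpha\to0$. The $\limsup$ of the conditional expectations is at most the left side of Proposition \ref{brownian}, hence at most $e^{-(a+\eps)nt}$. This is a contradiction.
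\end{proof}

\subsection{Proof of Proposition \ref{upper}}

Suppose $V\ge(1-6\eps)kT$, and let $\Gamma_1,\dots,\Gamma_k$ be any ordered family in the definition of $\Psi$. By (C1), in a good cell each $h_i$ is within $\sqrt\rho$ of the corresponding path. This has three consequences.

First, the $h_i$ are ordered, so the inequalities in the definition of $Y_{g,j}$ hold in every good cell.

Second, at a given time the heights $h_i$ of different groups occupy disjoint subintervals of $[0,\rho W]$. So for each $j$,
$$\sum_{g:\,(g,j)\text{ good}}d(S^g(s_j))\le\rho W+2\sqrt\rho\,G\le(1+\eps)k.$$

Third, we can pass from $F(h)$ to the $F(S^g)$. Remove the points outside good cells by (F1), separate the groups by (F3), and move the points by (F2). The result is
\begin{multline*}
\Big|\int_0^TF(h)\,ds-\sum_{(g,j)\text{ good}}\int_{s_j}^{s_j+t}F(S^g)\,ds\Big|\\
\le M(kT-V)+MGJt+M\sqrt\rho\,V\le8\eps MkT.
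\end{multline*}

Since $|\lambda|M\le1$ and $\pi^2/3<4$, these bounds give
$$\Psi\le e^{(\pi^2/3+12\eps)kT}\prod_{(g,j)\text{ good}}Y_{g,j}.$$
Therefore in all cases $\Psi\le\Psi^*$, where
$$\Psi^*=e^{kT}\one_{\{V<(1-6\eps)kT\}}+e^{(\pi^2/3+12\eps)kT}\sum_{\mathcal G}\prod_{(g,j)\in\mathcal G}Y_{g,j}.$$
The sum is over all sets $\mathcal G$ of cells with $nt|\mathcal G|\ge(1-6\eps)kT$. There are at most $2^{GJ}\le e^{\eps kT}$ of them.

Given $\F_{s_j}$, the variables $Y_{g,j}$ for different $g$ are independent, and they are $\F_{s_j+t}$-measurable. Conditioning successively and using Lemma \ref{onecell}, each product has expectation at most
$$e^{-ant|\mathcal G|}\le e^{-(a-30\eps)kT}.$$
Together with Lemma \ref{fewbad}, this gives
$$\E\Psi^*\le e^{-2kT}+\exp\Big(-kT\Big(\frac{\pi^2}6-\eta|\lambda|-45\eps\Big)\Big).$$
Since $\pi^2/6<2$, the terms $e^{-2kT}$ are negligible. The factor $(2A)^k$ is $e^{o(kT)}$ as $L\to\infty$. This proves the proposition. \hfill$\square$

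\section{The lower bound}

\begin{prop}\label{lower}
For every $\eps>0$, in the dilute limit,
$$\phi(N\ge k)\ge\exp\Big(-\tau kL-kT\Big(\frac{\pi^2}6+\eps\Big)\Big).$$
\end{prop}

\begin{proof}
We build $n$ disjoint clusters in a strip and then stack copies of the strip. Take $\Lambda=n-1$. By (\ref{E0}) we can fix $n$ so that $E:=E_0+1$ satisfies $E/n<\pi^2/6+\eps$.
\smallskip

\noindent\emph{Chains in a strip.} Let $U$ be a closed ball in the chamber $\mathbb W$. By the eigenfunction expansion, for a large enough $t$ and all $z\in U$,
$$\P_z(B\text{ stays in }\mathbb W\text{ on }[0,t],~B(t)\in\operatorname{int}U)\ge2e^{-Et}.$$
This event is open in path space.

Let $\mathbb W_\rho$ be the part of $\mathbb W$ where all $n+1$ gaps in $0<z_1<\dots<z_n<\Lambda$ exceed $\rho^{1/4}$. Consider $n$ independent chains with rescaled paths $S=(S_1,\dots,S_n)$. By (C2) and the compactness of $U$, the following holds for small $\rho$. Suppose the pieces over $s$ are short and $S(s)\in U$. Then, with conditional probability at least $e^{-Et}$, all pieces over $[s,s+t]$ are short, $S$ stays in $\mathbb W_\rho$ during this time, and $S(s+t)\in U$.

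Fix an initial piece $\gamma_-$ and a final piece $\gamma_+$ of positive weight. For small $\rho$ we can choose $u_1,\dots,u_n$ in column $0$ so that the rescaled heights of the points $u_i+X(\gamma_-)$ form a point of $U$. Start the chains at these points. Let $\mathcal A$ be the event that, up to time $T+1$, all pieces are short and $S$ stays in $\mathbb W_\rho$. The first pieces are all short with probability at least $\frac12$, so iterating the bound above gives
\begin{equation}\label{PA}
\P(\mathcal A)\ge\tfrac12e^{-E(T+1+t)}.
\end{equation}

\noindent\emph{From chains to clusters.} Stop each chain at its first junction with $x_1\ge L$. Put $\gamma_-$ before it and $\gamma_+$ after it. On $\mathcal A$, each resulting graph is within lattice distance $O(\rho^{-1/2})$ of its path. The paths have slopes at most $1$, and are separated vertically by $\rho^{-3/4}$ from each other and from the sides of the strip.

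Thus for small $\rho$ the following event $\mathcal E$ holds: the $n$ graphs are disjoint, lie in the strip $0<x_2<\Lambda/\rho$, and reach column $L$. Their total displacements lie in
$$\mathcal X=\{x:L\le x_1\le L+1/\rho,~|x_2|\le\Lambda/\rho\}.$$
Put $\nu=\sum_{x\in\mathcal X}\nu_x$ and translate the $i$th factor of $\nu^{\otimes n}$ by $u_i$. We have shown that
$$\nu^{\otimes n}(\mathcal E)\ge(w_-(\gamma_-)w_+(\gamma_+))^n\,\P(\mathcal A).$$

Below, $C$ denotes constants which may depend on $n$ and $\rho$ but not on $L$. The size of $\mathcal X$ and the mass of $\nu$ are at most $C$. For large $L$, Theorem \ref{OZ} shows that $\nu$ is within $Ce^{-cL}$ of $\sum_{x\in\mathcal X}\M_x$ in total variation, where $c$ does not depend on $\rho$. The latter measure is at most $Ce^{\tau L}$ times the law of $\Cl(0)$.

Let $Q$ be the probability of $\mathcal E$ for the clusters of $u_1,\dots,u_n$ in $n$ independent configurations of law $\phi$. Then
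$$Q\ge C^{-1}e^{-n\tau L}\big(\P(\mathcal A)-Ce^{-cL}\big).$$
When $E\rho^2/\kappa<c$ the error term is negligible compared with (\ref{PA}). So for large $L$,
$$Q\ge C^{-1}e^{-n\tau L-ET}.$$

\noindent\emph{Stacking.} Stack $G=\lceil k/n\rceil$ copies of the strip, each of height $\lceil\Lambda/\rho\rceil$. Since $\Lambda=n-1$, they fit in the rows of $R$ when $W$ is large. Sum Lemma \ref{below} over all choices of the $nG$ clusters. With $\phi$-probability at least $Q^G$, the $nG$ starting points lie in distinct clusters which stay in these rows and reach column $L$.

Each such cluster contains a path crossing $R$ inside $R$, so $N\ge k$. Finally
$$-G\log Q\le\tau kL+kT\,E/n+O(L+W)$$
at fixed $\rho$, and $L+W=o(kT)$.
\end{proof}

\section{Free energy and local statistics}

\begin{proof}[Proof of Theorem \ref{cubic}]
Combine (\ref{reduction}) and Proposition \ref{upper}, for $\lambda=0$, with Proposition \ref{lower}. We have $kL\sim\rho LW$ and $kT\sim\rho^3LW/\kappa$, while the boundary condition and the factor $2^W$ contribute only $e^{O(L+W)}$.
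\end{proof}

\begin{proof}[Proof of Theorem \ref{threehalves}]
We may use the free boundary condition. By Lemma \ref{decomp}, a cluster from column $0$ reaches column $L$ with $\phi$-probability at most $Ae^{-\tau L}$, for some $A\ge1$. So (\ref{reduction}) gives $\phi^0_R(N\ge j)\le(2A)^We^{-\tau jL}$ for all $j\le W$. Since $N\le W$, this proves the first claim.

Put $b=\pi^2/(6\kappa)$ and $\sigma=\mu-\tau>0$. Given $\eps\in(0,b/2)$, choose $\rho_0$ so that the error in Theorem \ref{cubic} is at most $\eps\rho^3$ for $\rho\le\rho_0$. By Proposition \ref{upper} we can also arrange that, with $k_0=\lceil\rho_0W\rceil$ and $L,W$ large,
$$Z_0(k_0)\le\exp(-\tau k_0L-b\rho_0^3LW/2).$$
For $j\ge k_0$, the independence of the clusters gives $Z_0(j)\le Z_0(k_0)(Ae^{-\tau L})^{j-k_0}$. Hence
$$e^{\mu Lj}\phi^0_R(N\ge j)\le(2A)^W\exp\big((\sigma-b\rho_0^3/2)LW\big).$$
So for $\sigma<b\rho_0^3/2$ the values $N\ge k_0$ make a vanishing contribution.

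For the other values, cut $[0,\rho_0]$ into finitely many short intervals, apply Theorem \ref{cubic} at their left endpoints, and let the mesh tend to $0$. In the other direction use $\phi^0_R[e^{\mu LN}]\ge e^{\mu L\rho W}\phi^0_R(N\ge\rho W)$. All limit points of $\frac1{LW}\log\phi^0_R[e^{\mu LN}]$ therefore lie between the two numbers
$$\max_{0\le\rho\le\rho_0}\big(\sigma\rho-(b\pm\eps)\rho^3\big).$$
The function $\sigma\rho-b\rho^3$ has its maximum at $\rho_*=\sqrt{2\kappa\sigma}/\pi$, with value $\frac23\sigma\rho_*$. This gives the asymptotic formula.

Now fix $\eta>0$. For $\eps$ small in terms of $\eta$, the maximum of $\sigma\rho-(b-\eps)\rho^3$ over $|\rho/\rho_*-1|\ge\eta$ is strictly smaller than the maximum of $\sigma\rho-(b+\eps)\rho^3$. So such values of $N/W$ have exponentially small weight, which is the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sine}]
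Fix $\eta\in(0,1]$. Apply Proposition \ref{upper} with $\lambda=\pm\lambda_0$ and $\eps=\eta\lambda_0/4$. By (\ref{reduction}) and Markov's inequality, in the dilute limit,
\begin{multline*}
\phi_R\Big(N\ge k,~\Big|\int_0^TF(h)\,ds\Big|>2\eta kT\Big)\\
\le\exp\Big(-\tau kL-kT\Big(\frac{\pi^2}6+\frac{3\eta\lambda_0}4\Big)+O(L+W)\Big).
\end{multline*}
Divide by the bound of Proposition \ref{lower}, taken with the same $\eps$. Given $N\ge k$, with probability tending to $1$ we then have
\begin{equation}\label{typical}
\Big|\int_0^TF(h)\,ds\Big|\le2\eta kT.
\end{equation}
Theorem \ref{cubic}, applied at the densities $\rho$ and $(1+\eta)\rho$, shows that also $N\le(1+\eta)k$ with conditional probability tending to $1$.

For a given configuration, consider the average of $1-e^{-\sum_{\xi\in\Xi}f(\xi)}$ over the column $x$ and the height $y$. It differs from
$$\frac1{\rho WT}\int_0^T\big(F(h(s))+mk\big)\,ds$$
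by at most $(2r+M(N-k))/(\rho W)$. The term $2r$ accounts for the restriction of $y$ to $[0,W]$, and the other term for the crossing clusters above the $k$th.

By (\ref{typical}) this average is within $(2+M)\eta+o(1)$ of $m$, with probability tending to $1$ as $L,W\to\infty$. It lies in $[0,1]$, so the same bound holds for its expectation. This is true for every small enough $\rho$, and $\eta$ was arbitrary.
\end{proof}

\section{Open question}

The cubic term does not see the thickness of the clusters. For a dilute Bose gas on a line, the first correction to the free fermion energy is a factor $1+2a\rho$, where $a$ is the two-body scattering length \cite{ARS}. Is there a number $a=a(p,q)$, determined by a pair of long clusters, for which the cost in Theorem \ref{cubic} is
$$\tau\rho+\frac{\pi^2}{6\kappa}\rho^3(1+2a\rho)+o(\rho^4)\,?$$
Lemmas \ref{above} and \ref{below} impose different constraints on clusters which come within a bounded distance of each other, so a finer comparison would be needed at this order.

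\end{document}
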